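\documentclass[a4paper, twoside, 11pt]{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage{algorithmic}

\newcommand{\Log}{\mbox{\sf L}}
\newcommand{\NL}{\mbox{\sf NL}}
\newcommand{\ULcoUL}{\mbox{\sf UL $\cap$ coUL}}
\newcommand{\eps}{\varepsilon}

\title{Distances in Planar DAGs and Edit Distance\\ are in $o(\log^2 n)$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We show that shortest and longest paths in planar directed acyclic graphs
with polynomially bounded integer weights can be computed in deterministic
space $O(\log^2 n/\log\log n)$. The same bound follows for the edit distance
and the longest common subsequence of two strings. To our knowledge, the best
previous bound for each of these problems was the $O(\log^2 n)$ of Savitch
\cite{Sav70}.
\end{abstract}

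\section{Introduction}

The distance problem asks for the length of a shortest path between two given
vertices of a graph. It is complete for \NL, and Savitch's theorem
\cite{Sav70} solves it in deterministic space $O(\log^2 n)$. For planar graphs
there is evidence that it is easier. Bourke, Tewari and Vinodchandran
\cite{BTV09} placed planar reachability in \ULcoUL. Thierauf and Wagner
\cite{TW08} extended this to distances, and Limaye, Mahajan and Nimbhorkar
\cite{LMN10} to longest paths in planar directed acyclic graphs (DAGs).
Distances were the one step of the isomorphism test of \cite{TW08} that could
not be carried out in \Log. Datta, Limaye and Nimbhorkar \cite{DLN08} put
$3$-connected planar graph isomorphism in \Log\ by doing without them. The
deterministic space bound for the distances themselves stayed at
$O(\log^2 n)$.

Better bounds are known in special cases. Distances are in \Log\ for
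series-parallel graphs \cite{JT07} and for graphs of bounded treewidth
\cite{EJT10}. Reachability is in \Log\ for planar DAGs with one source
\cite{ABCDR09}, and even with $2^{O(\sqrt{\log n})}$ sources \cite{SV12}. The
best studied planar distance problem is edit distance, which is a distance in
an acyclic grid. It can be computed in logarithmic time on a CREW PRAM
\cite{ACDM19}. Polynomial-time algorithms with slightly sublinear space are
known for longest common subsequence \cite{KHO21}, and in the catalytic model
for both problems \cite{CDKMR26}. None of these results gives $o(\log^2 n)$
space. In this paper we obtain space $O(\log^2 n/\log\log n)$ for exact
distances in all planar DAGs, and hence for these string problems.

A distance in a planar DAG is an entry of an iterated $(\min,+)$-product of
Monge matrices. Savitch's algorithm multiplies two factors at each level of
its recursion and spends $O(\log n)$ bits on the level. We multiply about
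$\sqrt{\log n}$ factors within the same number of bits. We can do this only
approximately, and only if a coarser estimate of the product is already
available. This gives a recursion with two parameters, the number of factors
and the precision. Every recursive call lowers one of the two and leaves the
other alone. The depth is therefore the sum of their ranges, which is
$O(\log n/\log\log n)$.

Several ingredients are classical. Monge matrices were used for parallel
string editing in \cite{AP88,AALM90}. Reweighting by a coarser solution is the
scaling method of Gabow \cite{Gab85}. Our use of a reference path resembles
the covers of Thorup \cite{Tho04}, and the interleaving of precision with size
resembles the pipelining in Cole's merge sort \cite{Col88}. What is new is the
refinement step in logarithmic space and the recursion built on it.

Section \ref{sec:prelim} collects the results we cite and the basic facts on
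Monge matrices. Section \ref{sec:alg} contains the algorithm and its analysis.
Section \ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $[N]$ for $\{1,\ldots,N\}$. All algorithms are deterministic, and $n$
is assumed to be sufficiently large.

\subsection{Space-bounded Computation}

When a procedure reads the output of another one, or calls an oracle, the
required bits are recomputed on demand. All intermediate outputs below have
polynomial length. So the space of a composition is, up to a constant factor,
the sum of the spaces of its stages. Connected components and spanning forests
of undirected graphs \cite{Rei08,NT95}, planar embeddings \cite{AM04,Rei08}
and traversals of ordered trees can be computed in log-space.

The next three results are used only in Section \ref{sec:reach}. The first is
stated in \cite{SV12} for sources, and we reverse all edges.

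\begin{lemma}[\cite{SV12}]\label{lem:sv}
Reachability in a planar DAG with $n$ vertices and at most $m$ sinks can be
decided in space $O(\log n+\log^2 m)$.
\end{lemma}

\begin{lemma}[\cite{SZ99}; see \cite{AKMPSV20} for this form]\label{lem:sz}
Let $W$ be a stochastic matrix of dimension at most $n$ with $O(\log n)$-bit
entries, and let $\tau\le n^{O(1)}$. The entries of $W^\tau$ can be computed
to within any fixed inverse polynomial additive error in space
$O(\log n\cdot\sqrt{\log(\tau+2)})$.
\end{lemma}

\begin{lemma}[\cite{LT80}]\label{lem:lt}
For every $b\ge1$, a planar graph with $m$ vertices has a set of
$O(m/\sqrt b)$ vertices whose removal leaves components of size at most $b$.
\end{lemma}

\subsection{Monge Matrices}

\begin{definition}
A matrix $M$ with entries in $\mathbb Z\cup\{\infty\}$ is Monge if
\[
M(x,y)+M(x',y')\le M(x,y')+M(x',y)
\qquad\mbox{whenever } x\le x' \mbox{ and } y\le y'.
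\]
If $M$ is finite, the right side minus the left side is called the mass of the
rectangle $[x,x']\times[y,y']$.
\end{definition}

The mass of a rectangle is the sum of the masses of the unit cells inside it.
So in a finite Monge matrix the mass is nonnegative, and it cannot decrease
when the rectangle grows. Adding a constant to a row or to a column changes no
mass. The $(\min,+)$-product is
$(A\otimes B)(x,y)=\min_z\,(A(x,z)+B(z,y))$. The following fact is standard.

\begin{lemma}\label{lem:product}
If $A$ and $B$ are Monge, then so is $A\otimes B$.
\end{lemma}

\begin{proof}
Let $x\le x'$ and $y\le y'$. Let $z$ attain the entry $(x,y')$ and let $z'$
attain the entry $(x',y)$. If $z\le z'$, use $z$ for $(x,y)$ and $z'$ for
$(x',y')$, and apply the Monge inequality of $B$. Otherwise use $z'$ for
$(x,y)$ and $z$ for $(x',y')$, and apply that of $A$. \qed
\end{proof}

\section{A Sub-Savitch Algorithm for Distances in Planar DAGs}\label{sec:alg}

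This section proves our main result.

\begin{theorem}\label{thm:main}
Let $G$ be a planar DAG on $n$ vertices whose edge weights are integers of
absolute value $n^{O(1)}$, and let $s,t$ be vertices of $G$. A shortest
$s$--$t$ path and its weight can be computed in space
$O(\log^2 n/\log\log n)$. The same holds for a longest path.
\end{theorem}

The usual dynamic programming tables for aligning two strings are planar DAGs
with $O(n^2)$ vertices. This gives the following consequence.

\begin{corollary}\label{cor:edit}
The edit distance and a longest common subsequence of two strings of length
$n$ can be computed in space $O(\log^2 n/\log\log n)$. So can weighted edit
distance and dynamic time warping distance, for polynomially bounded integer
costs.
\end{corollary}

For Theorem \ref{thm:main} it suffices to compute distances. A shortest path
is then found by repeatedly following the first edge $(u,v)$ with
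$w(u,v)+d(v,t)=d(u,t)$. Longest paths are found by negating the weights. We
reduce the distance problem to the following statement about matrices.

\begin{theorem}\label{thm:monge}
Let $A_1,\ldots,A_m$ be finite Monge matrices of compatible dimensions.
Suppose that $m$, the dimensions, and the absolute values of the entries are
all at most $n$. Then $A_1\otimes\cdots\otimes A_m$ can be computed in space
$O(\log^2 n/\log\log n)$.
\end{theorem}

An optimal solution for a product of $k$ factors consists of $k-1$
intermediate indices. We cannot afford to store them. Instead we store only a
rounded description of how much each factor contributes. A coarse estimate
keeps these numbers small. The Monge property turns the question whether the
description can be realized into a reachability problem in a strip of width
$k$. The algorithm has three steps.
\begin{enumerate}
\item Delete the vertices that lie on no $s$--$t$ path and sort the others
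topologically. This uses the reachability test of Section \ref{sec:reach}.
\item Write the distance as a product of Monge matrices, as in Section
\ref{sec:matrices}.
\item Evaluate the product by Algorithm \ref{alg:est}. Each of its calls runs
the refinement step, Algorithm \ref{alg:refine}.
\end{enumerate}
The main work is in step 3, which occupies Sections \ref{sec:ladders} to
\ref{sec:exact}. In the grids of Corollary \ref{cor:edit}, step 1 is trivial.

\subsection{Turning the graph into Monge matrices}\label{sec:matrices}

\begin{lemma}\label{lem:reduce}
There is a log-space algorithm, with an oracle for reachability in planar
DAGs, that does the following. Given $G,s,t$ as in Theorem \ref{thm:main},
with $s\ne t$ and $t$ reachable from $s$, it outputs finite Monge matrices
with polynomially bounded entries. Their product is the $1\times1$ matrix
$d(s,t)$.
\end{lemma}

\begin{proof}
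We may assume that $G$ is connected, and we embed it in the sphere.

We first bring $s$ and $t$ onto a common face, by the unrolling construction
of \cite{ABCDR09}. A path in a spanning tree of the dual gives a simple curve
from $s$ to $t$ that meets no other vertex and crosses each edge at most once.
Let $\delta(e)\in\{-1,0,1\}$ be the signed number of times that $e$ crosses
it. Form a graph with vertices $(v,i)$ for $|i|\le n$. For each edge
$e=(u,v)$, add the edges from $(u,i)$ to $(v,i+\delta(e))$, with the weight of
$e$. Identify all copies of $s$, and all copies of $t$.

This graph is drawn by cutting the sphere along the curve and gluing $2n+1$
copies in a row. So it is planar, with $s$ and $t$ on the outer face. Its
directed walks project to directed walks of $G$ of the same weight, and every
$s$--$t$ path of $G$ lifts to it. Hence it is acyclic and has the same
distance from $s$ to $t$.

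Next we use the oracle to delete the vertices that lie on no $s$--$t$ path. We
sort the others by their number of ancestors. This gives a topological order
$s=v_1,\ldots,v_m=t$. Add an auxiliary edge $e_0$ from $s$ to $t$ and fix a
planar embedding. For $1\le i<m$, let $C_i$ be the set of edges other than
$e_0$ that go from $\{v_1,\ldots,v_i\}$ to a later vertex. To order $C_i$,
contract the first incoming edge of each of $v_2,\ldots,v_i$ and delete the
loops. This merges $v_1,\ldots,v_i$ into one vertex $\sigma_i$. List $C_i$
clockwise around $\sigma_i$, starting after $e_0$. A traversal of the
contracted tree computes this list in log-space.

Let $1<i<m$. We claim that the edges entering $v_i$ form an interval of
$C_{i-1}$, and that $C_i$ arises by replacing this interval with the edges
leaving $v_i$. The parallel edges from $\sigma_{i-1}$ to $v_i$ divide the
sphere into regions. The vertices after $v_i$ induce a connected graph, since
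each of them reaches $t$. So they lie in one region, and so do $e_0$ and all
other edges of $C_{i-1}$. This proves the first assertion. Contracting an edge
of the interval and deleting the loops gives the second.

For $1<i<m$ define $A_i$, with rows $C_{i-1}$ and columns $C_i$, as follows.
Put $A_i(e,e)=0$ if $e$ belongs to both sets. Put $A_i(e,e')=w(e')$ if $e$
enters $v_i$ and $e'$ leaves it. All other entries are $\infty$. Let $A_1$ be
the row vector of the weights of $C_1$, and let $A_m$ be the zero column
indexed by $C_{m-1}$. The product of these matrices is $d(s,t)$.

By the claim, the finite entries of $A_i$ form blocks along the diagonal, and
each column is constant within its block. Suppose $x<x'$ and $y<y'$, and the
right side of the Monge inequality is finite. Then all four entries lie in one
block, and equality holds. So $A_i$ is Monge.

It remains to remove the infinite entries. Let $\Lambda$ be larger than $2m$
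times the largest absolute value of a weight. Multiply each $A_i$ on both
sides by the square matrices with entries $\Lambda|x-y|$, which are Monge. The
results are finite, and Monge by Lemma \ref{lem:product}. Any use of an entry
with $x\ne y$ costs more than it can save, so the product is unchanged. \qed
\end{proof}

\subsection{Passing through a sequence of ladders}\label{sec:ladders}

We now solve the reachability problem to which the refinement step is reduced.
Let $V=[N]$ and $V'=[N']$, regarded as disjoint sets. A nondecreasing map
$\psi:V\to[N'+1]$ defines a \emph{merged list} of $V\cup V'$. In it both sets
keep their order, and $x\in V$ precedes $y\in V'$ exactly when $\psi(x)\le y$.

\begin{definition}
A ladder from $V$ to $V'$ consists of such a merged list, a division of the
list into intervals called blocks, a set of usable elements, and a direction,
forward or backward. It links $x\in V$ to $y\in V'$ if both are usable, both
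lie in the same block, and $y$ is reached from $x$ by moving along the list in
the given direction.
\end{definition}

\begin{lemma}\label{lem:ladders}
Let $V_0=\{s\},V_1,\ldots,V_k=\{t\}$ be sets of size at most $n$, where
$k\le n$. Suppose we have oracle access to a ladder from $V_{i-1}$ to $V_i$
for each $i\in[k]$. In space $O(\log n+k^2)$ we can decide whether there are
$z_i\in V_i$ such that ladder $i$ links $z_{i-1}$ to $z_i$ for every $i$.
\end{lemma}

\begin{proof}
We first combine the $k$ merged lists into one. Append a dummy element to each
$V_i$, and let the map $\psi_i$ of ladder $i$ send dummy to dummy. The maps
$\psi_i$ are then the parent function of an ordered forest whose levels are
the $V_i$. Let $v_1,\ldots,v_T$ be its post-order with the dummies omitted.
This list is computable in log-space.

Since the maps are nondecreasing, each level appears in increasing order.
Moreover, $x\in V_{i-1}$ appears before its parent and after every smaller
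element of $V_i$. So the restriction of the list to $V_{i-1}\cup V_i$ is the
merged list of ladder $i$.

Define a digraph on the nodes $(i,\tau)\in[k]\times[T]$.
\begin{itemize}
\item Join $(i,\tau-1)$ and $(i,\tau)$ by an edge in the direction of ladder
$i$, unless $v_\tau$ is the first element of a block of ladder $i$.
\item Add an edge from $(i,\tau)$ to $(i+1,\tau)$ if $v_\tau\in V_i$ is usable
in both ladder $i$ and ladder $i+1$.
\end{itemize}
Let $v_\tau\in V_{i-1}$ and $v_{\tau'}\in V_i$ be usable in ladder $i$. They
are linked exactly when $(i,\tau)$ reaches $(i,\tau')$ within row $i$. So the
answer is yes exactly when $s$ and $t$ are usable and the node of $s$ in row
$1$ reaches the node of $t$ in row $k$.

Every edge stays within a column or joins adjacent columns. We can therefore
sweep from left to right, as in the simulation of two-way automata
\cite{She59}. After column $\tau$ we store the reachability relation of the
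subgraph on columns $1,\ldots,\tau$, restricted to the nodes of column $\tau$
and the terminals seen so far. The next relation is obtained by a transitive
closure on at most $2k+2$ nodes. This takes $O(k^2)$ bits, in addition to
$O(\log n)$ bits of counters. \qed
\end{proof}

\subsection{Refining an estimate}\label{sec:refine}

Let $M_1,\ldots,M_k$ be finite Monge matrices, where $M_i$ has rows $V_{i-1}$
and columns $V_i$, with $V_0=\{s\}$ and $V_k=\{t\}$. A \emph{route} is a
sequence $z_0,\ldots,z_k$ with $z_i\in V_i$, and its cost is
$\sum_i M_i(z_{i-1},z_i)$. Let $g_i(x)$ be the least cost of continuing from
$x\in V_i$ to $t$. We want to estimate $g_0(s)$.

We have no access to the $M_i$ themselves. We are given integers
$1\le\eps\le\Delta$ and oracles for integer estimates with
\[
|\tilde M_i(x,y)-M_i(x,y)|\le\eps ,\qquad
|\tilde g_i(x)-g_i(x)|\le\Delta ,\qquad \tilde g_k(t)=0 .
\]
The matrices $\tilde M_i$ need not be Monge. We assume that $k$, the
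dimensions and all numbers are polynomially bounded in $n$.

\paragraph{Reduced costs.}
Put
\[
c_i(x,y)=M_i(x,y)+\tilde g_i(y)-\tilde g_{i-1}(x).
\]
This matrix is Monge. The cost of a route equals
$\tilde g_0(s)+\sum_i c_i(z_{i-1},z_i)$. Let $\tilde c_i$ be defined in the
same way from $\tilde M_i$. It is computable, and it differs from $c_i$ by at
most $\eps$.

Fix $i$ and drop it from the notation for $c$ and $\tilde c$. We always have
$M_i(x,y)+g_i(y)\ge g_{i-1}(x)$. Call $(x,y)$ \emph{tight} if equality holds.
Every row contains a tight pair, and an optimal route uses only tight pairs.
Call $(x,y)$ \emph{close} if $\tilde c(x,y)\le3\Delta$. Then
\begin{equation}\label{eq:basic}
c\ge-2\Delta \mbox{ everywhere},\qquad
c\le2\Delta \mbox{ on tight pairs},\qquad
c\le4\Delta \mbox{ on close pairs}.
\end{equation}
In particular, tight pairs are close.

\paragraph{Blocks.}
For a row $x$ let
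\begin{align*}
l(x)&=\min\{y : (x',y)\mbox{ is close for some } x'\ge x\},\\
r(x)&=\max\{y : (x',y)\mbox{ is close for some } x'\le x\}.
\end{align*}
Both functions are nondecreasing, and $l(x)\le y\le r(x)$ for every close pair
$(x,y)$. In particular $l(x)\le r(x)$.

Put $f_1=1$. Given $f_j$, put $y_j=r(f_j)$, and let $f_{j+1}$ be the first row
with $l(f_{j+1})>y_j$. Stop at $j=q$ if there is no such row. Both sequences
are strictly increasing. The rows $f_1,\ldots,f_q$ start intervals
$I_1,\ldots,I_q$ that partition $V_{i-1}$. With $y_0=0$ and $y_{q+1}=|V_i|$,
we have
\begin{equation}\label{eq:blocks}
y_{j-1}<l(x)\le y_j\le r(x)\le y_{j+1}\qquad\mbox{for all } x\in I_j .
\end{equation}

We consider two \emph{sides}. Each assigns to $I_j$ a set $J_j$ of columns and
a reference row $u_j$.
\begin{itemize}
\item On the left side, $J_j=(y_{j-1},y_j]$ and $u_j$ is the first row of
$I_j$.
\item On the right side, $J_j=(y_j,y_{j+1}]$ and $u_j$ is the last row of
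$I_j$.
\end{itemize}
On either side the sets $J_j$ are disjoint. By (\ref{eq:blocks}), every close
pair lies in some $I_j\times J_j$ on one of the two sides.

Fix a side. For $(x,y)\in I_j\times J_j$ write
\begin{equation}\label{eq:split}
c(x,y)=a(x)+b(y)+\mu(x,y),
\end{equation}
where $a(x)=c(x,y_j)-c(u_j,y_j)$ and $b(y)=c(u_j,y)$. The remainder is
\[
\mu(x,y)=c(x,y)+c(u_j,y_j)-c(x,y_j)-c(u_j,y).
\]
It is the mass of the \emph{rectangle of} $(x,y)$, which is
$[u_j,x]\times[y,y_j]$ on the left side and $[x,u_j]\times[y_j,y]$ on the
right side. Define $\tilde a,\tilde b,\tilde\mu$ by the same formulas from
$\tilde c$. Their sum is $\tilde c(x,y)$, and their errors are at most
$2\eps$, $\eps$ and $4\eps$, respectively.

\begin{lemma}\label{lem:small}
If $(x,y)\in I_j\times J_j$ is tight, then $a(x)$, $b(y)$ and $\mu(x,y)$ have
absolute value at most $20\Delta$.
\end{lemma}

\begin{proof}
We first bound $c(z,y_j)$ for an arbitrary row $z\in I_j$. There is a close
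pair $(z',l(z))$ with $z'\ge z$, and a tight pair $(z,w)$ with $w\ge l(z)$.
The Monge inequality and (\ref{eq:basic}) give
\[
c(z,l(z))\le c(z,w)+c(z',l(z))-c(z',w)\le 8\Delta .
\]
There is also a close pair $(z'',y_j)$ with $z''\le f_j\le z$. Since
$l(z)\le y_j$, we get
\[
c(z,y_j)\le c(z'',y_j)+c(z,l(z))-c(z'',l(z))\le14\Delta .
\]
Apply this to $z=x$ and $z=u_j$. With (\ref{eq:basic}) it yields
$|a(x)|\le16\Delta$ and $0\le\mu(x,y)\le20\Delta$. Finally $b(y)\ge-2\Delta$,
and $b(y)\le c(x,y)-a(x)\le18\Delta$ by (\ref{eq:split}). \qed
\end{proof}

\paragraph{Profiles.}
A \emph{profile} chooses, for each $i\in[k]$, a side and three multiples
$\alpha_i,\beta_i,\gamma_i$ of $\eps$ in $[-25\Delta,25\Delta]$. Its
\emph{value} is $\sum_i(\alpha_i+\beta_i+\gamma_i)$. A pair $(x,y)$ of $M_i$
is \emph{admissible} if it lies in some $I_j\times J_j$ on the chosen side,
and
\begin{enumerate}
\item $\tilde a(x)\le\alpha_i$ and $\tilde b(y)\le\beta_i$;
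\item some $(x',y')\in I_j\times J_j$ has $\tilde\mu(x',y')\le\gamma_i$, and
its rectangle contains that of $(x,y)$.
\end{enumerate}

\begin{lemma}\label{lem:isladder}
For every profile, the admissible pairs of $M_i$ are the linked pairs of a
ladder. This ladder can be computed in log-space from the oracles and the
profile.
\end{lemma}

\begin{proof}
Let $x\in I_j$. On the left side, the rectangle of $(x',y')$ contains that of
$(x,y)$ when $x'\ge x$ and $y'\le y$. Let $\psi(x)$ be the least $y'\in J_j$
such that $\tilde\mu(x',y')\le\gamma_i$ for some $x'\ge x$ in $I_j$. If there
is none, put $\psi(x)=y_j+1$. Condition 2 then says that $\psi(x)\le y$. We
choose the forward direction.

On the right side, containment means $x'\le x$ and $y'\ge y$. Let $\psi(x)$ be
one more than the greatest $y'\in J_j$ such that $\tilde\mu(x',y')\le\gamma_i$
for some $x'\le x$ in $I_j$. If there is none, put $\psi(x)=y_j+1$. Condition
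2 then says that $y<\psi(x)$. We choose the backward direction.

In both cases $\psi$ is nondecreasing on $I_j$. It maps $I_j$ into
$[y_{j-1}+1,y_j+1]$ on the left side, and into $[y_j+1,y_{j+1}+1]$ on the
right side. So $\psi$ is nondecreasing on all rows, and each $I_j\cup J_j$ is
an interval of the merged list. These intervals are the blocks. The columns
that lie in no $J_j$ come at one end of the list and form a further block with
no usable element. Any other element is usable if it meets condition 1.

The functions $l$ and $r$ are computed by two nested loops. The block of a row
or column is found by generating the pairs $(f_j,y_j)$ one after another,
keeping only a constant number of them. Everything else takes a constant
number of further loops. \qed
\end{proof}

\begin{algorithm}
\caption{Procedure $\mathit{refine}(\tilde M,\tilde g,\eps,\Delta)$}
\label{alg:refine}
\begin{algorithmic}
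\STATE Input: Oracles for the estimates $\tilde M_i$ and $\tilde g_i$, with
errors $\eps$ and $\Delta$.
\STATE Output: An estimate of $g_0(s)$.
\FORALL{profiles}
\STATE Use Lemmas \ref{lem:ladders} and \ref{lem:isladder} to test whether
some route has only admissible pairs.
\ENDFOR
\STATE Return $\tilde g_0(s)$ plus the least value of a profile that passed
the test.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:refine}
Algorithm \ref{alg:refine} returns an integer within $7k\eps$ of $g_0(s)$. Not
counting the oracles, it uses space $O(\log n+k^2+k\log(2\Delta/\eps))$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be an admissible pair of $M_i$, with $(x',y')$ as in condition 2.
Mass is monotone under inclusion, so
$\mu(x,y)\le\mu(x',y')\le\gamma_i+4\eps$. By (\ref{eq:split}) and condition 1,
\[
c_i(x,y)\le\alpha_i+\beta_i+\gamma_i+7\eps .
\]
Sum this along a route. Every profile that passes the test therefore has value
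at least $g_0(s)-\tilde g_0(s)-7k\eps$.

Conversely, take an optimal route, and let $(x,y)$ be its pair in $M_i$. This
pair is tight, so it lies in some $I_j\times J_j$ on one of the sides. Choose
that side. Let $\alpha_i,\beta_i,\gamma_i$ be
$\tilde a(x),\tilde b(y),\tilde\mu(x,y)$ rounded up to multiples of $\eps$. By
Lemma \ref{lem:small} they lie in $[-25\Delta,25\Delta]$. The pair is
admissible, with $(x',y')=(x,y)$, and
\[
\alpha_i+\beta_i+\gamma_i\le\tilde c_i(x,y)+3\eps\le c_i(x,y)+4\eps .
\]
So some profile of value at most $g_0(s)-\tilde g_0(s)+4k\eps$ passes the
test.

A profile takes $O(k\log(2\Delta/\eps))$ bits. The test takes
$O(\log n+k^2)$ bits. \qed
\end{proof}

\subsection{Obtaining the exact product}\label{sec:exact}

We now prove Theorem \ref{thm:monge}. Put
\[
k=\lfloor\sqrt{\log n}\rfloor,\qquad \lambda=7k,\qquad
H=\lceil\log_k n\rceil,\qquad Q=3\lambda^H .
\]
Multiply all entries of the input by $Q$. Let $P$ be the least integer with
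$\lambda^P\ge Qn^2$. Then $\lambda^H$ and $\lambda^P$ are polynomial in $n$,
and $H+P=O(\log n/\log\log n)$.

For $0\le a<b\le m$ let $A_{a,b}=A_{a+1}\otimes\cdots\otimes A_b$. This matrix
is Monge by Lemma \ref{lem:product}, and its entries have absolute value at
most $Qn^2$. Algorithm \ref{alg:est} estimates these entries. Its parameter
$h$ limits the number of factors, and $p$ is the precision.

\begin{algorithm}
\caption{Procedure $\mathit{est}(h,p;\,a,x,b,y)$}
\label{alg:est}
\begin{algorithmic}
\STATE Input: $0\le h\le H$, $0\le p\le P$, indices with $1\le b-a\le k^h$, a
row $x$ and a column $y$.
\STATE Output: An estimate of $A_{a,b}(x,y)$.
\STATE If $b-a=1$, return $A_b(x,y)$.
\STATE If $p=0$, return $0$.
\STATE Choose $a=a_0<a_1<\cdots<a_{k'}=b$ with $k'\le k$ and all gaps at most
$k^{h-1}$.
\STATE Let $M_i=A_{a_{i-1},a_i}$, with $M_1$ restricted to row $x$ and
$M_{k'}$ to column $y$.
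\STATE Put $\eps=\lambda^{h-1+P-p}$ and $\Delta=\lambda^2\eps$.
\STATE Return the output of $\mathit{refine}$, answering its queries by
\STATE \qquad $\tilde M_i(z,z')=\mathit{est}(h-1,p;\,a_{i-1},z,a_i,z')$,
\STATE \qquad $\tilde g_i(z)=\mathit{est}(h,p-1;\,a_i,z,b,y)$ for $i<k'$, and
$\tilde g_{k'}(y)=0$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:est}
The value $\mathit{est}(h,p;\,a,x,b,y)$ is within $\lambda^{h+P-p}$ of
$A_{a,b}(x,y)$. It is computed in space $O((h+p+1)\log n)$.
\end{lemma}

\begin{proof}
We use induction on $h+p$. If $b-a=1$, which includes the case $h=0$, the
answer is exact. If $p=0$, the error is at most $Qn^2\le\lambda^P$.

Otherwise, by induction, the estimates $\tilde M_i$ have error at most
$\lambda^{h-1+P-p}=\eps$. The estimates $\tilde g_i$ have error at most
$\lambda^{h+P-p+1}=\Delta$. By Lemma \ref{lem:refine}, the output has error at
most $7k'\eps\le\lambda^{h+P-p}$.

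All numbers that occur are polynomially bounded in $n$. So one call uses
$O(\log n+k^2+k\log\lambda)=O(\log n)$ bits of its own. It has one recursive
call open at a time, and every recursive call lowers $h+p$ by one. \qed
\end{proof}

The call $\mathit{est}(H,P;\,0,x,m,y)$ has error at most $\lambda^H=Q/3$.
Dividing by $Q$ and rounding to the nearest integer gives the exact entry of
the original product. The space is
$O((H+P)\log n)=O(\log^2 n/\log\log n)$. This proves Theorem \ref{thm:monge}.

\subsection{Testing reachability in planar DAGs}\label{sec:reach}

It remains to implement the oracle of Lemma \ref{lem:reduce} within our space
bound. We reduce the number of sinks in rounds until Lemma \ref{lem:sv}
applies. Put $D=2^{\lceil\sqrt{\log n}\rceil}$, so that $D\ge\ln n$.

Each round splits a planar graph into small pieces. Random walks were used for
this purpose in \cite{KSS21}. The entropy inequality in the next proof is of
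the kind used in \cite{BDKY15}.

\begin{lemma}\label{lem:partition}
Let $\Gamma$ be a simple planar graph with $m\le n$ vertices. In space
$O(\log^{5/4}n)$ we can find a set $B$ of $O(m/D)$ vertices such that every
component of $\Gamma-B$ has at most $D^{21}$ vertices.
\end{lemma}

\begin{proof}
At most $6m/D$ vertices have degree above $D$. Put them into $B$ and delete
their edges. Let $E$ be the set of remaining edges. Let $W$ be the symmetric
stochastic matrix with $W(u,v)=1/(2D)$ for $uv\in E$ and with the remaining
weight on the diagonal. Then $W(v,v)\ge1/2$. Let $\pi_v^\tau$ be row $v$ of
$W^\tau$. All norms below are $\ell_1$-norms.

\emph{Adjacent vertices have similar rows.} Let $h_\tau$ be the sum over $v$
of the entropies of $\pi_v^\tau$, so that $0\le h_\tau\le m\ln m\le mD$. For
some $\tau<D^6$ we have $h_{\tau+1}-h_\tau\le m/D^5$. Fix this $\tau$, and
write $\pi_v=\pi_v^\tau$ and $\pi'_v=\pi_v^{\tau+1}=\sum_uW(v,u)\pi_u$. Since
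$W$ is doubly stochastic, Pinsker's inequality gives
\[
h_{\tau+1}-h_\tau=\sum_{v,u}W(v,u)\,\mathrm{KL}(\pi_u\,\|\,\pi'_v)
\ge\frac12\sum_{v,u}W(v,u)\,\|\pi_u-\pi'_v\|^2 .
\]
For an edge $uv$ we have
$\|\pi_u-\pi_v\|^2\le2\|\pi_u-\pi'_v\|^2+2\|\pi_v-\pi'_v\|^2$. Sum this over
both orientations of all edges, and use $\deg(v)\le2D\,W(v,v)$. We obtain
\[
\sum_{uv\in E}\|\pi_u-\pi_v\|^2\le4D(h_{\tau+1}-h_\tau)\le4m/D^4 .
\]
As $|E|\le3m$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:similar}
\sum_{uv\in E}\|\pi_u-\pi_v\|=O(m/D^2).
\end{equation}

\emph{The rows can be rounded.} By Lemma \ref{lem:lt}, some set $Y$ of
$O(m/D^9)$ vertices leaves components of size at most $D^{18}$. This set is
used only in the analysis. Let $o_v$ be the probability that the walk from $v$
visits $Y$ at one of the times $0,\ldots,\tau$. The uniform distribution is
stationary, so $\sum_vo_v\le D^6|Y|=O(m/D^3)$. All but $o_v$ of the mass of
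$\pi_v$ lies on at most $D^{18}$ vertices.

Put $R=D^{21}$. By Lemma \ref{lem:sz}, in space $O(\log^{5/4}n)$ we can
compute integers $a(v,z)\ge0$ with $R\pi_v(z)-2\le a(v,z)\le R\pi_v(z)$. Let
\[
S_v=\{(z,j):1\le j\le a(v,z)\},\qquad \ell_v=1-|S_v|/R .
\]
Then $\ell_v=\|\pi_v-a(v,\cdot)/R\|\le2/D^3+o_v$, and so
$\sum_v\ell_v=O(m/D^3)$. The symmetric difference of $S_u$ and $S_v$ has size
at most $R(\|\pi_u-\pi_v\|+\ell_u+\ell_v)$. By (\ref{eq:similar}) and the
degree bound, these sizes sum to $O(Rm/D^2)$ over all edges.

\emph{Sampling.} Choose a set $\Omega\subseteq V(\Gamma)\times[R]$ pairwise
independently, so that each element has probability between $D/R$ and $2D/R$.
A linear hash function modulo a prime does this with a seed of $O(\log n)$
bits. Add $v$ to $B$ if $S_v\cap\Omega$ is empty, or if it differs from
$S_u\cap\Omega$ for some edge $uv\in E$.

The expected number of vertices of the second kind is
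$O(D/R)\cdot O(Rm/D^2)=O(m/D)$. Only $O(m/D^3)$ vertices have $\ell_v>1/2$.
Every other vertex is of the first kind with probability at most $2/D$, by
Chebyshev's inequality. So the expected size of $B$ is $O(m/D)$. We try all
$\tau<D^6$ and all seeds, and keep the smallest $B$.

For any of these choices, the vertices $v$ of a component of $\Gamma-B$ have
the same nonempty set $S_v\cap\Omega$. So there is one $z$ with
$\pi_v(z)\ge1/R$ for all of them. Since $\sum_v\pi_v(z)=1$, there are at most
$R$ such vertices. \qed
\end{proof}

\begin{lemma}\label{lem:reach}
Reachability in planar DAGs can be decided in space $O(\log^{7/4}n)$.
\end{lemma}

\begin{proof}
Delete the edges leaving the target $t$, so that $t$ is a sink. Suppose there
are $m>D^{21}$ sinks. One round proceeds as follows.

Every other vertex selects its first outgoing edge. The selected edges form
$m$ trees, each directed towards a sink. Contracting the trees, and discarding
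directions, loops and parallel edges, gives a planar graph $\Gamma$. Compute
$B$ by Lemma \ref{lem:partition}, and add the tree of $t$ to it. For a
component $K$ of $\Gamma-B$, let $U_K$ be the union of its trees. The subgraph
induced by $U_K$ has at most $D^{21}$ sinks. Delete every vertex of $U_K$ that
has no path, within this subgraph, to a vertex with an edge leaving $U_K$. By
Lemma \ref{lem:sv}, this test takes space $O(\log n)$.

A deleted vertex cannot reach $t$, since $t\notin U_K$. So we answer no if the
source is deleted, and otherwise the answer is preserved. An edge leaving
$U_K$ ends in a tree of $B$, and these trees are not changed. Hence every
surviving vertex of $U_K$ still has an outgoing edge. The only sinks left are
the roots of the trees in $B$. Their number is $O(m/D)+1\le m/\sqrt D$.

After $O(\sqrt{\log n})$ rounds at most $D^{21}$ sinks remain, and Lemma
\ref{lem:sv} finishes the computation. Each round takes space
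$O(\log^{5/4}n)$. \qed
\end{proof}

By Lemma \ref{lem:reach}, the test whether $t$ is reachable and the reduction
of Lemma \ref{lem:reduce} run in space $O(\log^{7/4}n)$. We compose them with
the algorithm of Theorem \ref{thm:monge}, applied with a polynomial in $n$ in
place of $n$. This proves Theorem \ref{thm:main}.

\section{Conclusion}\label{sec:concl}

We have shown that exact distances in planar DAGs, and with them edit distance
and longest common subsequence, can be computed in asymptotically less space
than Savitch's algorithm uses. In particular, none of these problems is hard
for \NL\ under log-space reductions, unless Savitch's theorem can be improved
for all of \NL.

The result has two limitations. First, the saving is a factor of
$\log\log n$. A profile has an entry for each factor, so we can multiply only
polylogarithmically many factors at a time. A bound of $O(\log^{2-\eps}n)$
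remains open. Second, we need acyclicity, because it provides nested cuts that
every path crosses exactly once. Our theorem does not cover distances in
undirected planar graphs, which are the ones used in \cite{TW08}, or in planar
digraphs with cycles. Extending it to these graphs is the natural next
problem.

\end{document}
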